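\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\def\Hnc{\mathbb{H}_{\mathbb{C}}^n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp growth of simplicial volume]{Sharp growth of the simplicial volume of complex hyperbolic manifolds and other locally symmetric spaces}
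\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gromov norm of the volume class of the irreducible symmetric spaces of noncompact type of any fixed rank, up to a factor that is subexponential in the dimension. For a closed quotient $M$ of dimension $m$ and volume entropy $h$ this gives $\|M\|=(h/\ee)^m\,\ee^{o(m)}\,\Vol(M)$. In particular, closed complex hyperbolic manifolds of complex dimension $n$ satisfy $\|M\|=(4\pi n/\ee)^n\,\ee^{o(n)}\,|\chi(M)|$.
\end{abstract}

\maketitle

\section{Introduction}

The simplicial volume $\|M\|$ of a closed locally symmetric space of noncompact type is a multiple of its volume, with a factor that depends only on the universal cover \cite{Gr,Th}. Lafont and Schmidt proved that this factor is positive (\cite{LS}, see also \cite{Bu3}) and asked for its value. The answer is known for real hyperbolic spaces \cite{Gr,Th} and for the product of two hyperbolic planes \cite{Bu2}. For complex hyperbolic surfaces, Pieters \cite{Pi} showed that $\frac{16}{3}\chi(M)\leq\|M\|\leq24\chi(M)$.

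In higher dimensions the published bounds do not give the order of magnitude. Let $m$ be the dimension and $h$ the volume entropy. In rank one, the straightening of \cite{LS} and the Jacobian estimate of \cite{BCG2} bound $\|M\|/\Vol(M)$ from below by roughly $(h/\sqrt{2\pi\ee})^m$. Gromov's smoothing inequality, as refined in \cite{BCG1}, bounds it from above by roughly $(h\sqrt m/\ee)^m$. The recent upper bound of \cite{MZZ} for K\"ahler manifolds also rests on Gromov's inequality. For real hyperbolic manifolds the ratio is $1/v_m$, where $v_m\sim\ee\sqrt m/m!$ is the volume of the regular ideal simplex \cite{HM}. The cycles that realize this value are built from reflections in hyperplanes, and no other irreducible symmetric space of noncompact type has such reflections.

We determine the growth of the ratio in every fixed rank. Write $\omega_X\in H_c^m(\Isom_0(X);\R)$ for the volume class of a symmetric space $X$, and put
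\[
\epsilon_m=\frac{\log\log m}{\log m}.
\]

\begin{Th}\label{norm}
For every $p\geq1$ there is a constant $C$ with the following property. If $X$ is an irreducible symmetric space of noncompact type of rank $p$, dimension $m\geq3$ and volume entropy $h$, then
\[
\ee^{-Cm\epsilon_m}\Big(\frac{\ee}{h}\Big)^m\leq\|\omega_X\|_\infty\leq C\Big(\frac{\ee}{h}\Big)^m.
\]
\end{Th}

By the proportionality principle this is a statement about simplicial volume.

\begin{Th}\label{simplicialvolume}
Let $X$ and $C$ be as in Theorem \ref{norm}. Every closed oriented manifold $M$ that is locally isometric to $X$ satisfies
\[
\frac1C\Big(\frac{h}{\ee}\Big)^m\Vol(M)\leq\|M\|\leq\ee^{Cm\epsilon_m}\Big(\frac{h}{\ee}\Big)^m\Vol(M).
\]
\end{Th}

Thus, in fixed rank, the quotient of the normalized entropy $h\,\Vol(M)^{1/m}$ by $\|M\|^{1/m}$ tends to $\ee$. When the volume is expressed through the Euler characteristic, the growth turns out to be the same for all these geometries.

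\begin{Cor}\label{euler}
If $M$ is as in Theorem \ref{simplicialvolume} and $\chi(M)\neq0$, then
\[
\Big(\frac{\|M\|}{|\chi(M)|}\Big)^{2/m}=\frac{2\pi m}{\ee}\,\big(1+O_p(\epsilon_m)\big).
\]
In particular, $(\|M\|/|\chi(M)|)^{1/n}\sim4\pi n/\ee$ for closed complex hyperbolic manifolds of complex dimension $n$.
\end{Cor}

Let $[c_\Phi]\in H^2_c(\mathrm{PU}(n,1);\R)$ be the K\"ahler class of $\Hnc$ for holomorphic curvature $-1$. Its norm is $\pi$ \cite{DT}, so its top power has norm at most $\pi^n$. For $n=2$ this is the upper bound used in \cite{Pi}. For large $n$ the norm is far smaller.

\begin{Cor}\label{kahler}
The classes $[c_\Phi]^n\in H_c^{2n}(\mathrm{PU}(n,1);\R)$ satisfy
\[
\lim_{n\to\infty}n\,\big\|[c_\Phi]^n\big\|_\infty^{1/n}=\ee.
\]
\end{Cor}

These results are asymptotic. They do not give the exact value in any one dimension, and for complex hyperbolic surfaces that value remains unknown.

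The upper bound in Theorem \ref{norm} comes from a sharp volume estimate for the barycentric simplices of \cite{LS}. Most of the work goes into the lower bound, where we need a substitute for reflections. We borrow them from a Euclidean space of slightly larger dimension, and argue as if $X$ were isometrically immersed in it. The construction draws on three classical ideas: Gromov's smoothing \cite{Gr}, Thurston's cancellation of mirror faces \cite{Th}, and Weyl's observation \cite{We1} that averaging over the normal directions of a submanifold leaves only its intrinsic curvature.

Section \ref{prelim} collects what we need about symmetric spaces, continuous cohomology and simplicial volume. Section \ref{results} derives Theorem \ref{simplicialvolume} and the corollaries from Theorem \ref{norm}, which is proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{Symmetric spaces of fixed rank}\label{spaces}
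Fix $p\geq1$. By the classification \cite{He}, all but finitely many irreducible symmetric spaces of noncompact type of rank $p$ are, up to scale, of the following form. Let $\F$ be the real numbers, the complex numbers or the quaternions, let $\dd=\dim_\R\F$, and let $q>p$. The space $\pp$ of $q\times p$ matrices over $\F$ has real dimension $m=\dd pq$. It carries the operator norm $\|Z\|$ and the Euclidean norm given by $|Z|^2=\frac1p\operatorname{Re}\tr Z^*Z$, and $|Z|\leq\|Z\|\leq\sqrt p\,|Z|$. Put
\[
X=\{Z\in\pp\mid\|Z\|<1\}.
\]
The identity component $G$ of $\mathrm U(q,p;\F)$ acts on $X$ by fractional linear transformations. The stabilizer $K$ of $0$ acts linearly and preserves both norms. We give $X$ the invariant metric that equals $|\cdot|$ on $T_0X=\pp$. For $p=1$ and $\F=\mathbb C$ this is complex hyperbolic space with holomorphic curvature $-4$.

The transvections in the direction $v\in\pp$ are generated by the vector field
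\begin{equation}\label{killing}
Z\mapsto v-Zv^*Z,
\end{equation}
and the curvature tensor is
\begin{equation}\label{curv}
R(u,v)w=-(uv^*-vu^*)w+w(u^*v-v^*u).
\end{equation}

Whenever we work with these spaces, $m$ is assumed to be large in terms of $p$. The letter $C$ and the symbol $O$ refer to constants that depend only on $p$, and $C$ may change from line to line. For linear maps between Euclidean spaces, $|\cdot|$ is the Hilbert--Schmidt norm.

Let $E_1,\dots,E_m$ be an orthonormal basis of $\pp$. For $u\in\pp$ the map $v\mapsto v^*u$ has rank at most $\dd p^2$ and norm at most $C|u|$, so
\begin{equation}\label{lowrank}
\sum_a\|E_a^*u\|^2\leq C|u|^2.
\end{equation}
Applying this to the four terms of \eqref{curv} gives
\begin{equation}\label{curvnorm}
\sum_{a,b,c}|R(E_a,E_b)E_c|^2\leq Cm^2.
\end{equation}

Let $2\rho$ be the sum of the positive roots, counted with multiplicity, so that $h=|2\rho|$. Let $\partial_FX$ be the $G$-orbit in the visual boundary of the direction dual to $\rho$.

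\begin{Le}\label{busemann}
We have $h=m+O(1)$. The Busemann function $B$ of a point of $\partial_FX$ satisfies $\tr\Hess B=h$ and $|\Hess B-\Id|\leq C$.
\end{Le}
\begin{proof}
The real diagonal matrices, with entries $H_1,\dots,H_p$, form a Cartan subspace. The positive roots are $H_i$, $2H_i$ and $H_i\pm H_j$ for $i<j$, with multiplicities $\dd(q-p)$, $\dd-1$ and $\dd$. Hence $2\rho=\sum_i(\dd q+O(1))H_i$. It follows that $h=m+O(1)$, and that the unit vector $H$ dual to $\rho$ has entries $H_i=1+O(1/m)$. The eigenvalues of $\Hess B$ are $0$, with multiplicity $p$, and the values of the positive roots at $H$. They are bounded, and all but $O(1)$ of them equal $1+O(1/m)$.
\end{proof}

\subsection{The volume form in continuous cohomology}\label{cohomology}
The continuous cohomology $H_c^*(G;\R)$ is computed by the continuous $G$-invariant functions on $X^{*+1}$ with the homogeneous coboundary. The \emph{Gromov norm} $\|\cdot\|_\infty$ of a class is the infimum of the supremum norms of its representatives. Alternation does not increase norms, so alternating representatives suffice.

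The van Est isomorphism identifies $H_c^*(G;\R)$ with the space of invariant forms on $X$. It is given by integration over any $G$-equivariant family of smooth simplices that depends continuously on the vertices and is compatible with faces (see \cite{Du}; two such families give cohomologous cocycles by Stokes' theorem). The class of the volume form $\vol$ is $\omega_X$.

We will use Gromov's smoothing in the following form. Let $c:X^{m+1}\to\R$ be a bounded, continuous, alternating, invariant cocycle, and extend it multilinearly to finite signed measures. A \emph{family of measures} will mean measures on $X$, parametrized by a manifold, with jointly $C^3$ densities and locally uniformly compact supports. A family $\nu$ of probability measures defines an $m$-form on the parameter manifold,
\[
\Omega(\nu)=c(\nu,d\nu,\dots,d\nu)=\int_{X^{m+1}}c(y_0,\dots,y_m)\,\nu(y_0)\,d\nu(y_1)\wedge\dots\wedge d\nu(y_m).
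\]
Here $\nu(y)$ is the density and $d$ acts on the parameters. Since $d\nu$ has total mass zero, the cocycle identity gives $d\Omega(\nu)=c(d\nu,\dots,d\nu)=0$.

\begin{Le}\label{smoothing}
If $c$ represents $\omega_X$ and $(\nu_x)_{x\in X}$ is a $G$-equivariant family of probability measures, then $\Omega(\nu)=\vol$.
\end{Le}
\begin{proof}
The form $\Omega(\nu)$ is invariant. Its van Est cocycle is the integral of $\Omega$ over the image under $\nu$ of the simplex with vertices $x_0,\dots,x_m$. Deform this image linearly to the affine simplex $\sum t_i\nu_{x_i}$, on which $\Omega=m!\,c(\nu_{x_0},\dots,\nu_{x_m})\,dt_1\wedge\dots\wedge dt_m$. By Stokes' theorem the van Est cocycle is cohomologous to $c(\nu_{x_0},\dots,\nu_{x_m})$. This differs from $c$ by the coboundary of $\sum_i(-1)^ic(x_0,\dots,x_i,\nu_{x_i},\dots,\nu_{x_{m-1}})$. So $\Omega(\nu)$ and $\vol$ have the same class, and are therefore equal.
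\end{proof}

\subsection{Simplicial volume and proportionality}
The \emph{simplicial volume} $\|M\|$ of a closed oriented manifold is the infimum of $\sum|a_j|$ over the real singular cycles $\sum a_j\sigma_j$ that represent the fundamental class. We use two proportionality principles. The first is due to Gromov and Thurston, in the form established by Bucher, and the second to Hirzebruch.

\begin{Pro}[\cite{Bu1,Hi}]\label{proportionality}
Let $M$ be a closed oriented manifold covered by a symmetric space $X$ of noncompact type with compact dual $X_u$. Then
\[
\|M\|=\frac{\Vol(M)}{\|\omega_X\|_\infty}\qquad\text{and}\qquad\frac{|\chi(M)|}{\Vol(M)}=\frac{\chi(X_u)}{\Vol(X_u)}.
\]
\end{Pro}

\section{Results}\label{results}

Theorem \ref{simplicialvolume} is Theorem \ref{norm} combined with the first identity of Proposition \ref{proportionality}.

\begin{proof}[Proof of Corollary \ref{euler}]
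We may discard finitely many spaces and take $X$ as in Section \ref{spaces}. Up to a double cover, $X_u$ is the Grassmannian of $p$-planes in $\F^{p+q}$. In our normalization its volume is
\[
p^{-m/2}\prod_{i=1}^p\frac{\Vol(S^{\dd(q+i)-1})}{\Vol(S^{\dd i-1})}=\Big(\frac{2\pi\ee}{m}\Big)^{m/2}m^{O(1)}.
\]
Its Euler characteristic is a positive integer, at most the number $\binom{p+q}{p}$ of Schubert cells. Since $h=m+O(1)$, Theorem \ref{simplicialvolume} and Proposition \ref{proportionality} give
\[
\frac{\|M\|}{|\chi(M)|}=\Big(\frac m\ee\Big)^m\Big(\frac{2\pi\ee}{m}\Big)^{m/2}\ee^{O(m\epsilon_m)}=\Big(\frac{2\pi m}{\ee}\Big)^{m/2}\ee^{O(m\epsilon_m)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{kahler}]
For holomorphic curvature $-1$ we have $h=n$ and $[c_\Phi]^n=n!\,\omega_X$. By Theorem \ref{norm}, the norm of this class is $n!\,(\ee/n)^{2n}\ee^{o(n)}=(\ee/n)^n\ee^{o(n)}$.
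\end{proof}

\section{Proof of Theorem \ref{norm}}\label{proof}

\begin{proof}[Proof of Theorem \ref{norm}]
The statement is invariant under scaling. Every $X$ has a closed oriented quotient \cite{Bo}, whose simplicial volume is positive \cite{LS,Bu3}. Hence $0<\|\omega_X\|_\infty<\infty$, and any finite set of spaces can be absorbed in the constant. So let $X$ be as in Section \ref{spaces}, with $m$ large. By Lemma \ref{busemann} and Stirling's formula, $(\ee/h)^m$ and $\sqrt m/m!$ agree up to a bounded factor. The two inequalities are therefore Propositions \ref{upper} and \ref{lower} below.
\end{proof}

\subsection{Upper bound}

\begin{Pro}\label{upper}
$\|\omega_X\|_\infty\leq C\sqrt m/m!$.
\end{Pro}
\begin{proof}
We recall the barycentric simplices of \cite{LS}, which build on \cite{BCG2,CF}. For $y\in X$ let $\mu_y$ be the probability measure on $\partial_FX$ that is invariant under the stabilizer of $y$. Given $x_0,\dots,x_m\in X$ and a point $t$ of the standard simplex $\Delta^m$, put $\mu=\sum t_i\mu_{x_i}$. The function $\int B_\xi\,d\mu(\xi)$ has positive definite Hessian and a unique minimum $x(t)$. The simplices $t\mapsto x(t)$ are as required in Section \ref{cohomology}, so it suffices to bound their volumes.

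At the point $x(t)$ put
\[
g_i=\int\nabla B_\xi\,d\mu_{x_i},\qquad\mathcal H=\int\nabla B_\xi\otimes\nabla B_\xi\,d\mu,\qquad\mathcal K=\int\Hess B_\xi\,d\mu.
\]
Then $|g_i|\leq1$, $\sum t_ig_i=0$ and $\tr\mathcal H=1$. Differentiation gives $\mathcal K\dot x=-\sum\dot t_ig_i$. In the coordinates $t_1,\dots,t_m$, the Jacobian of the simplex thus has absolute value $D/\det\mathcal K$, where $D$ is the absolute value of the determinant with columns $(1,g_i)$. We have
\begin{equation}\label{twobounds}
D\leq C\sqrt m\qquad\text{and}\qquad D^2\prod_it_i=\det\Big(\sum_it_i\,g_i\otimes g_i\Big)\leq\det\mathcal H.
\end{equation}
For the first bound, divide the first row by $\sqrt m$ and apply Hadamard's inequality.

Let $k$ be the least eigenvalue of $\mathcal K$. By Lemma \ref{busemann}, $|\mathcal K-\Id|\leq C$ and $\tr\mathcal K=m+O(1)$. In particular at most $C$ eigenvalues are less than $1/2$. Using $\log(1+y)\geq y-y^2$ for the others, we get
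\begin{equation}\label{detK}
\det\mathcal K\geq C^{-1}\min(k,1)^C.
\end{equation}

Suppose that $k\leq1$, and let $v$ be a corresponding unit eigenvector. The operator $J=-R(\cdot,v)v$ is positive semidefinite, with eigenvalues at most $C$. In a symmetric space $-R(\cdot,\nabla B)\nabla B=(\Hess B)^2$. Since $X$ is Einstein, this gives $\tr J=|\Hess B|^2\geq m/2$. So the eigenvectors of $J$ with eigenvalue at least $1/4$ span a subspace $V$ of dimension $j\geq m/C$. The same identity gives
\[
\tr(J\mathcal H)=\int|\Hess B_\xi\,v|^2\,d\mu\leq C\la\mathcal Kv,v\ra=Ck.
\]
The compressions of $\mathcal H$ to $V$ and $V^\perp$ therefore have traces at most $Ck$ and $1$, and
\[
\det\mathcal H\leq\Big(\frac{Ck}{j}\Big)^j\Big(\frac1{m-j}\Big)^{m-j}\leq C^mk^{m/C}m^{-m}.
\]
For large $m$ this power of $k$ outweighs the one in \eqref{detK}. By \eqref{twobounds}, the Jacobian is then at most $C^mk^{m/C}m^{-m/2}\prod t_i^{-1/2}$. Moreover
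\[
\int_{\Delta^m}\prod_it_i^{-1/2}\,dt=\frac{\pi^{(m+1)/2}}{\Gamma(\frac{m+1}2)}\leq C^mm^{-m/2}.
\]
Hence there is $k_0>0$, depending only on $p$, such that the set $\{k\leq k_0\}$ contributes at most $m^{-m}$ to the volume. On its complement the Jacobian is at most $C\sqrt m$, by \eqref{twobounds} and \eqref{detK}. As $\Delta^m$ has measure $1/m!$, the proposition follows.
\end{proof}

\subsection{Lower bound}
Fix a bounded, continuous, alternating, invariant cocycle $c$ that represents $\omega_X$. We must show that $\|c\|_\infty$ is not much smaller than $1/m!$.

To explain the plan, pretend that $X$ is isometrically immersed in a Euclidean space of dimension $m+o(m)$ which is tiled by regular simplices. A point $x\in X$ then lies in a simplex. Project the vertices to $T_xX$, regard them as points of the bounded model of $X$ centered at $x$, blur them slightly, and weight them by the barycentric coordinates of $x$. This gives a family of measures $\nu$. By \eqref{killing}, a change of center acts on the bounded model almost as a translation. So the blurred vertices hardly move in $X$ when $x$ moves, essentially only the weights vary, and $\Omega(\nu)$ has size about $m!\,\|c\|_\infty$.

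Neither the tiling nor the immersion is available. In place of the tiling we average a single polytope over all Euclidean isometries. In place of the immersion we use a formal solution of the Gauss equation. That solution has to be truncated, and we will show that the resulting error is negligible.

\subsubsection{An estimate for $\Omega$}
Suppose that a family of probability measures satisfies $d\nu(y)=\sigma(y)\nu(y)$, where $\sigma(y)$ is a $1$-form in the parameters. Its \emph{Fisher form} is the quadratic form $I=\int\sigma(y)^2\,\nu(y)$. A positive semidefinite quadratic form $Q$ induces a seminorm $|\cdot|_Q$ on multivectors, which is increasing in $Q$.

\begin{Le}\label{mixture}
Let $n\geq m$, and let $\nu_1,\dots,\nu_n$ be families of probability measures with Fisher forms $I_i$. Let $\varphi_i\geq0$ be smooth functions with sum $w>0$, and put $\mu=\sum\varphi_i\nu_i$. Given numbers $z_i>0$, set
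\[
Q=\sum_i\big((d\varphi_i)^2+z_i\varphi_iI_i\big),\qquad\Lambda=\sum_i\varphi_i/z_i.
\]
Then every $m$-vector $\Xi$ satisfies
\[
|\Omega(\mu/w)(\Xi)|\leq\|c\|_\infty\,m!\,w^{-m}\binom nm^{1/2}\ee^{\sqrt{m\Lambda}}\,|\Xi|_Q.
\]
\end{Le}
\begin{proof}
Since $c$ is alternating, $\Omega(\mu/w)=w^{-m-1}c(\mu,d\mu,\dots,d\mu)$. On the disjoint union of $n$ copies of $X$, let $\hat\mu$, $\sigma$ and $z$ be equal to $\varphi_i\nu_i$, $\sigma_i$ and $z_i$ on the $i$-th copy. For a set $J$ of $m-j$ indices put
\[
f_J(y_1,\dots,y_j)=\Big(\bigwedge_{i\in J}d\varphi_i\wedge\sigma(y_1)\wedge\dots\wedge\sigma(y_j)\Big)(\Xi).
\]
Expanding $d\mu=\sum d\varphi_i\,\nu_i+\sum\varphi_i\sigma_i\nu_i$ in each slot, we find
\[
|c(\mu,d\mu,\dots,d\mu)(\Xi)|\leq\|c\|_\infty\,w\sum_{j=0}^m\frac{m!}{j!}\sum_{|J|=m-j}\int|f_J|\,\hat\mu^{\otimes j}.
\]
The Cauchy--Binet formula reads
\[
|\Xi|_Q^2=\sum_{j=0}^m\frac1{j!}\sum_{|J|=m-j}\int f_J^2\,(z\hat\mu)^{\otimes j}.
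\]
By the Cauchy--Schwarz inequality and the bound $\binom n{m-j}\leq\binom nm m^j/j!$,
\[
\sum_{|J|=m-j}\int|f_J|\,\hat\mu^{\otimes j}\leq\Big(\binom n{m-j}\Lambda^jj!\Big)^{1/2}|\Xi|_Q\leq\binom nm^{1/2}(m\Lambda)^{j/2}|\Xi|_Q.
\]
Now sum over $j$.
\end{proof}

\subsubsection{Blurred points}
Let $\psi$ be the probability density on $\pp$ that is proportional to $(1-|y|^2/r^2)_+^m$. For $u\in\pp$ with $\|u\|+\sqrt p\,r<1$, the measure $\nu^r_{0,u}=\psi(Z-u)\,dZ$ has compact support in $X$. It depends $K$-equivariantly on $u$. Translating by $G$, we obtain an equivariant family $\nu^r_{x,u}$, parametrized by an open subset of $TX$. We write a tangent vector to $TX$ as $(v,\dot u)$, where $v$ is the velocity of $x$ and $\dot u$ is the covariant derivative of $u$.

\begin{Le}\label{blur}
At each point, the Fisher form of this family satisfies
\[
I(v,\dot u)\leq Cmr^{-2}|v+\dot u|^2+\mathcal E(v),
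\]
where $\mathcal E$ is a positive semidefinite quadratic form with $\tr\mathcal E\leq C(mr^{-2}+m^2r^2)$.
\end{Le}
\begin{proof}
We may take $x=0$. Write $Z=u+y$, and let $\E$ denote expectation with respect to $\psi(y)\,dy$. For a vector field $V$ put $\mathrm D(V)=\dv V+\la V,\nabla\log\psi\ra$. Transvections realize parallel transport, so \eqref{killing} gives
\[
\sigma(v,\dot u)=-\mathrm D(v+\dot u)+\mathrm D(Zv^*Z).
\]
The direction $\hat y=y/|y|$ is uniformly distributed. It is independent of $b=|y|^2/r^2$, which has the beta distribution with parameters $m/2$ and $m+1$. We have $\nabla\log\psi=-\ell y/|y|^2$ with $\ell=2mb/(1-b)$, and beta integrals give
\[
\E\ell=m,\qquad\operatorname{Var}\ell=\frac{3m^2}{m-1},\qquad\E|\nabla\log\psi|^2=\frac{3m^3}{(m-1)r^2}.
\]
For a constant field $V$ it follows that $\E\,\mathrm D(V)^2\leq Cmr^{-2}|V|^2$. For a linear field $V=Ay$ we have $\mathrm D(V)=\tr A-\ell\la A\hat y,\hat y\ra$. The variable $\la A\hat y,\hat y\ra$ has mean $\tr A/m$ and variance at most $2|A|^2/m^2$, so $\E\,\mathrm D(V)^2\leq C|A|^2$.

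Take $\mathcal E(v)=2\,\E\,\mathrm D(Zv^*Z)^2$. To bound its trace, write
\[
Zv^*Z=uv^*u+A_{u,v}\,y+yv^*y,\qquad A_{u,v}\,y=yv^*u+uv^*y,
\]
and let $v$ run through the basis $E_a$. By \eqref{lowrank},
\[
\sum_a|uE_a^*u|^2\leq C|u|^4,\qquad\sum_a|A_{u,E_a}|^2\leq Cm|u|^2.
\]
So the constant fields contribute at most $Cmr^{-2}$ and the linear fields at most $Cm$. The quadratic field $yv^*y$ has differential $A_{y,v}$. The same two bounds, with $y$ in place of $u$, give
\[
\sum_a\mathrm D(yE_a^*y)^2\leq Cm^2r^2+Cr^4|\nabla\log\psi|^2,
\]
and the expectation of the right side is at most $Cm^2r^2$.
\end{proof}

\subsubsection{The Euclidean model}
Let $L$ be an integer with $m/\log m\leq L\leq m/2$. It will be chosen at the end, and until then no constant depends on it. Put
\begin{gather*}
s=2L,\qquad N=m+s,\qquad\gamma=\big(\lfloor m^{3/4}\rfloor+\tfrac12\big)^{-1},\\
\varepsilon=m^{-1/20},\qquad\lambda=1-5\varepsilon,\qquad z=m^{-19/20}.
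\end{gather*}
Let $\delta_0,\dots,\delta_N$ be the standard basis of $\R^{N+1}$. Let $W$ be the affine hyperplane $\sum t_i=1$, with direction space $W_0$. Consider the truncated simplex
\[
P=\{t\in W\mid0\leq t_i\leq\gamma\text{ for all }i\}.
\]
The truncation prevents any one vertex from carrying much weight. Choose a smooth function $\varphi$ with $|\varphi'|\leq1$, $\varphi(y)=y$ for $y\leq\gamma/3$, $\varphi>0$ on $(0,\gamma)$, and $\varphi(\gamma)=0$. For $t\in P$ define weights and vertices by
\[
\varphi_i=\varphi(t_i),\qquad w=\sum_i\varphi_i,\qquad\boldsymbol\varphi=\sum_i\varphi_i\delta_i,\qquad b_i=w\delta_i-\boldsymbol\varphi\in W_0.
\]
We have $0\leq\varphi_i\leq\gamma$, $w\leq1$ and $|\boldsymbol\varphi|^2\leq\gamma$. Also $w>0$, because $1/\gamma$ is not an integer. Furthermore
\begin{equation}\label{moment}
\sum_i\varphi_i\,b_i\otimes b_i=w^2\sum_i\varphi_i\,\delta_i\otimes\delta_i-w\,\boldsymbol\varphi\otimes\boldsymbol\varphi\leq\gamma\,\Id.
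\end{equation}

\begin{Le}\label{weight}
The mean of $w^{-m}$ over $P$ is at most $\exp(Cm^{3/4}\log m)$.
\end{Le}
\begin{proof}
The polytope $P$ fills at least half of the simplex $\Delta^N$, since $(N+1)(1-\gamma)^N\leq1/2$. At most $k=\lfloor3/\gamma\rfloor$ coordinates of $t$ exceed $\gamma/3$. Thus $w\geq\sum_{i\notin J}t_i$ for some set $J$ of $k$ indices. For fixed $J$ and $t$ uniform in $\Delta^N$, this sum has the beta distribution with parameters $N+1-k$ and $k$. As $k\leq s$, its moment of order $-m$ is finite and equals $\binom Nk/\binom sk$. Summing over $J$ bounds the mean by $2(N+1)^{2k}$.
\end{proof}

Let $\mathcal F$ be the bundle of pairs $(x,F)$, where $x\in X$ and $F:T_xX\to W_0\subset\R^{N+1}$ is a linear isometric embedding. The group $G\times\Isom(W)$ acts transitively on $\mathcal F\times W$. Here $G$ acts on the source of $F$, and an isometry of $W$ acts on $t\in W$ and, through its linear part, on the target of $F$.

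We will need two kinds of tangent vectors to $\mathcal F\times W$. Along the \emph{horizontal lift} of $v\in T_xX$, the point $x$ has velocity $v$, the map $F$ is parallel, and $\dot t=\lambda^{-1}Fv$. A \emph{vertical vector} $\dot F$ is a variation of $F$ with $x$ and $t$ fixed. The group preserves both kinds, and preserves the norms $|v|$ and $|\dot F|$.

Put $r=\varepsilon/\sqrt p$. Take the nearest point projection of $\pp$ onto the convex set $\{\|u\|\leq1-2\varepsilon\}$, and convolve it with a smooth radial probability density supported in $\{|u|\leq r\}$. The resulting map $\varrho$ is smooth, $K$-equivariant and $1$-Lipschitz. It takes values in the same convex set, and it is the identity on $\{\|u\|\leq1-3\varepsilon\}$. By equivariance it is defined on every $T_xX$. On $\mathcal F\times P$ we now define the $G$-equivariant families
\[
u_i=\varrho(\lambda F^Tb_i),\qquad\nu_i=\nu^r_{x,u_i},\qquad\nu=\frac1w\sum_{i=0}^N\varphi_i\nu_i.
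\]
Let $I_i$ be the Fisher form of $\nu_i$. The next lemma makes precise that the vertices hardly move.

\begin{Le}\label{fisher}
On the sum of the horizontal lift of $v$ and a vertical vector $\dot F$,
\[
z\sum_i\varphi_iI_i\leq\mathcal D(v)+Cm^{-3/5}|\dot F|^2.
\]
Here $\mathcal D$ is a positive semidefinite quadratic form, depending on $(x,F,t)$. For all $x$ and $t$, the mean of $\exp(\tr\mathcal D)$ over $F$ is at most $\exp(Cm^{19/20})$.
\end{Le}
\begin{proof}
Write $\dot u_i=A_iv+d\varrho(\lambda\dot F^Tb_i)$. By \eqref{moment}, $\sum\varphi_i|\dot F^Tb_i|^2\leq\gamma|\dot F|^2$. Since $zmr^{-2}=p\,m^{3/20}$, Lemma \ref{blur} gives the inequality with a form $\mathcal D$ that satisfies
\begin{equation}\label{traceD}
\tr\mathcal D\leq Cm^{3/20}\sum_i\varphi_i|\Id+A_i|^2+Cm^{19/20}.
\end{equation}
For $y\in W_0$ we have $\sum y_j=0$, and hence
\[
y+db_i(y)=\sum_j\big(1-\varphi'(t_j)\big)\,y_j\,(\delta_j-\delta_i).
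\]
At most $3/\gamma$ terms of the sum are nonzero, so $|\Id+F^T\circ db_i\circ F|^2\leq24/\gamma$.

Call $i$ \emph{good} if $\|F^T\delta_i\|\leq1+\varepsilon$. For such an index
\[
\|\lambda F^Tb_i\|\leq\lambda(1+\varepsilon+\sqrt{p\gamma})<1-3\varepsilon,
\]
so $A_i=F^T\circ db_i\circ F$ and $|\Id+A_i|^2\leq24/\gamma$. For the other indices $|\Id+A_i|^2\leq Cm$, because $\varrho$ is $1$-Lipschitz. Their number is at most $\varepsilon^{-2}f(F)^2$, where
\[
f(F)=\Big(\sum_i\big(\|F^T\delta_i\|-1\big)_+^2\Big)^{1/2}.
\]
As $\varphi_i\leq\gamma$, inequality \eqref{traceD} becomes
\[
\tr\mathcal D\leq Cm^{19/20}+Cm^{1/2}f(F)^2.
\]

In rank one $f=0$ and we are done. In general, let $U$ be uniform on the unit sphere of $\pp$. The real components of $U^*U-\Id$ are quadratic forms in $U$ with bounded eigenvalues and mean zero, so $\E\|U^*U-\Id\|^2\leq C/m$. For uniform $F$, the vector $F^T\delta_i$ has length at most $1$ and uniformly distributed direction. Since $(\|U\|-1)_+\leq\|U^*U-\Id\|$, we get $\E f^2\leq C$. The function $f$ is $\sqrt p$-Lipschitz for the Hilbert--Schmidt norm. Concentration of measure on $\mathrm{SO}(N)$ \cite{GM} thus shows that $f>C+y$ has probability at most $C\ee^{-Ny^2/C}$ for all $y>0$. Therefore $\E\exp(Cm^{1/2}f^2)\leq\exp(O(m^{1/2}))$, which proves the lemma.
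\end{proof}

We compare $\nu$ with the family $\nu_*=\nu^{r_*}_{x,0}$, where $r_*=1/(2\sqrt p)$. It depends only on $x$. By Lemma \ref{smoothing}, $\Omega(\nu_*)=\vol$, and by Lemma \ref{blur} its Fisher form satisfies $\tr I_*\leq Cm^2$. Consider the family $\tau\nu+(1-\tau)\nu_*$ on $[0,1]\times\mathcal F\times P$ and put
\[
T=\int_0^1\iota_{\partial_\tau}\Omega\big(\tau\nu+(1-\tau)\nu_*\big)\,d\tau,\qquad\text{so that}\qquad dT=\Omega(\nu)-\vol.
\]

For a $G$-invariant form $\alpha$ on $\mathcal F\times P$, let $1_P\alpha$ be its extension by zero to $\mathcal F\times W$, and put
\[
\Av\alpha=\int_{\Isom(W)}g^*(1_P\alpha)\,dg.
\]
The Haar measure is normalized so that the sets $\{g\mid gt\in P\}$ have measure $1$. On such a set, $gF$ and $gt$ are independent and uniformly distributed. The form $\Av\alpha$ is invariant under $G\times\Isom(W)$, and in particular it is smooth.

\begin{Le}\label{reflection}
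$\vol=\Av\Omega(\nu)-d\Av T$.
\end{Le}
\begin{proof}
A facet of $P$ lies in a hyperplane $t_j=0$ or $t_j=\gamma$, and in both cases $\varphi_j=0$ on it. So $\nu_j$ has weight zero there, and every $b_i$ with $i\neq j$ has vanishing $j$-th coordinate. These $b_i$ are fixed by the linear part of the reflection of $W$ in the facet. Consequently the restrictions of $\nu$ and $T$ to the product of $\mathcal F$ with the facet are invariant under this reflection.

In the sense of distributions, $d(1_PT)-1_P\,dT$ is a sum over the facets. Each term is the surface measure of the facet times $\mathbf n\wedge T$, where $\mathbf n$ is the inward unit conormal. It involves only the restriction of $T$, so the reflection changes its sign. Its integral over $\Isom(W)$ is therefore zero. Thus $d\Av T=\Av dT=\Av\Omega(\nu)-\vol$.
\end{proof}

\subsubsection{A formal isometric immersion}
An isometric immersion of $X$ in $W$, rescaled by $\lambda^{-1}$, would give a section of $\mathcal F\times W$ along which we could pull back Lemma \ref{reflection}. We now construct an algebraic substitute for this pullback. It is a truncated Chern--Weil homomorphism, with the Stiefel manifold in its usual role of universal bundle \cite{NR}.

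Extend $E_1,\dots,E_m$ to a frame on $X$ by the transvections along the geodesics from $0$. Let $e_a$ be the dual coframe, and let $\varpi_{ab}=\la E_a,\nabla E_b\ra$ and $R_{ab}$ be the connection and curvature forms. At $x=0$ we have $\varpi=0$, $de=0$ and $d\varpi=R$. Put $F_a=F(E_a)$, and let $n_1,\dots,n_s$ be an orthonormal basis of the orthogonal complement of the image of $F$ in $W_0$. Define $A_{ab}=\la F_a,dF_b\ra$ and
\begin{gather*}
\theta_{ab}=A_{ab}-\varpi_{ab},\qquad S_{ak}=\la dF_a,n_k\ra,\\
\eta_a=\lambda\la F_a,dt\ra-e_a,\qquad\zeta_k=\lambda\la n_k,dt\ra.
\end{gather*}
The forms $e_a$, $\theta_{ab}$ for $a<b$, $S_{ak}$, $\eta_a$ and $\zeta_k$ are a coframe of $\mathcal F\times W$. The subspace $\theta=\eta=\zeta=0$ is $\mathcal T\oplus\mathcal S$, where $\mathcal T$ consists of the horizontal lifts and $\mathcal S$ of the vertical vectors with $F^T\dot F=0$. The $e_a$ and $S_{ak}$ are orthonormal coordinates on it. Put
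\[
Y_{ab}=\sum_kS_{ak}\wedge S_{bk},\qquad\Theta_a=\sum_kS_{ak}\wedge\zeta_k.
\]
Along the section given by an immersion we would have $\theta=\eta=\Theta=0$, and $Y=R$ would be the Gauss equation.

Fix a point of $\mathcal F\times W$ over $x=0$. Its stabilizer in $\Isom(W)$ is $\mathrm O(s)$, acting on the index $k$. Let $\alpha$ be an $\mathrm O(s)$-invariant exterior $j$-form at this point. By the first fundamental theorem of invariant theory \cite{We2}, $\alpha$ is a polynomial in $e$, $\theta$, $\eta$, $Y$ and $\Theta$. For $l\leq L$ we define an exterior form $\Pi_l\alpha$ on $\pp$ in three steps: set $\theta=\eta=\Theta=0$, keep the part of degree $l$ in $Y$, and replace $Y_{ab}$ by $R_{ab}$. We also put
\[
\Pi=\sum_{l=0}^L\Pi_l,\qquad\|\alpha\|_l=\sup\big\{|\alpha(\Xi)|\ \big|\ \Xi\in\Lambda^{j-2l}\mathcal T\otimes\Lambda^{2l}\mathcal S,\ |\Xi|\leq1\big\}.
\]

We will use the following inequality for a $2$-form $\phi$ and a $j$-form $\beta$ on a Euclidean space, which is familiar from the theory of fermion pairs \cite{Ya}:
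\begin{equation}\label{wedge}
|\phi\wedge\beta|\leq\sqrt{j/2+1}\;|\phi|\,|\beta|.
\end{equation}
To see it, write $\phi=\sum\phi_i\,e_{2i-1}\wedge e_{2i}$ in a suitable orthonormal coframe. Every $(j+2)$-form $\beta'$ satisfies $\sum_i|\iota_{2i}\iota_{2i-1}\beta'|^2\leq(j/2+1)|\beta'|^2$. The Cauchy--Schwarz inequality then bounds the adjoint of $\phi\wedge\cdot$ as required.

\begin{Le}\label{substitution}
For $l\leq L$, the form $\Pi_l\alpha$ does not depend on the polynomial chosen to represent $\alpha$. If $\alpha$ has degree $m$, then
\[
|\Pi_l\alpha|\leq\big(C\sqrt{m\log m}\,\big)^l\,\|\alpha\|_l.
\]
\end{Le}
\begin{proof}
Let $\mathbf n=(n_{ab})_{a<b}$ run over the multi-indices of size $l$. The first two steps produce a sum $\sum\beta_{\mathbf n}\wedge Y^{\mathbf n}/\sqrt{\mathbf n!}$, where the $\beta_{\mathbf n}$ are forms on $\pp$. This sum is the component of $\alpha$ measured by $\|\alpha\|_l$.

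Expand $Y^{\mathbf n}$, and keep the monomials in the $S_{ak}$ that involve $l$ distinct indices $k$. There are $\binom sl l!/\mathbf n!$ of them, each with coefficient $\pm\mathbf n!$, and each of them determines $\mathbf n$. Since $\binom sl l!\geq L^l$, we obtain
\[
\|\alpha\|_l^2\geq L^l\sum_{\mathbf n}|\beta_{\mathbf n}|^2.
\]
In particular $\alpha$ determines the $\beta_{\mathbf n}$, which proves the first claim.

By \eqref{wedge}, $|R^{\mathbf n}|^2\leq l!\prod|R_{ab}|^{2n_{ab}}$. If $\alpha$ has degree $m$, then $\beta_{\mathbf n}$ and $R^{\mathbf n}$ have complementary degrees, so $|\beta_{\mathbf n}\wedge R^{\mathbf n}|\leq|\beta_{\mathbf n}|\,|R^{\mathbf n}|$. The Cauchy--Schwarz inequality and the multinomial theorem give
\[
|\Pi_l\alpha|^2\leq\Big(\sum_{\mathbf n}|\beta_{\mathbf n}|^2\Big)\Big(\sum_{a<b}|R_{ab}|^2\Big)^l\leq\Big(\frac{Cm^2}{L}\Big)^l\|\alpha\|_l^2,
\]
where we used \eqref{curvnorm}. Finally, $L\geq m/\log m$.
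\end{proof}

Invariant forms on $X$ are closed, so a true equivariant pullback would kill $d\Av T$. The map $\Pi$ does so except for one term at the truncation degree. Let $\iota_{ab}$ denote contraction with the vertical vector dual to $\theta_{ab}$.

\begin{Le}\label{truncation}
If $\beta$ is a form on $\mathcal F\times W$ that is invariant under $G\times\Isom(W)$, then
\[
\Pi\,d\beta=-\sum_{a<b}\Pi_L(R_{ab}\wedge\iota_{ab}\beta).
\]
\end{Le}
\begin{proof}
The forms $e$, $\theta$, $\eta$, $Y$ and $\Theta$ are invariant under $\Isom(W)$. They are the components of $G$-equivariant tensors in a frame that is transported by elements of $G$. Hence $\beta$ is a polynomial in them with constant coefficients.

In matrix notation, the definitions give
\[
dA=-A\wedge A+Y,\qquad d(e+\eta)=-A\wedge(e+\eta)+\Theta.
\]
We use these equations and their exterior derivatives over $x=0$, where $A=\theta$. Modulo the ideal generated by $\theta$, $\eta$ and $\Theta$, they yield
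\[
de\equiv d\eta\equiv0,\qquad dY\equiv0,\qquad d\theta\equiv Y-R,\qquad d\Theta\equiv Y\wedge e.
\]
Write
\[
\beta=\beta_0+\sum_{a<b}\theta_{ab}\wedge\beta_{ab}+\sum_a\eta_a\wedge\beta_a+\sum_a\Theta_a\wedge\beta_a'+\cdots.
\]
The displayed coefficients are polynomials in $e$ and $Y$, and the omitted terms have at least two factors among $\theta$, $\eta$ and $\Theta$. Then
\[
d\beta\equiv\sum_{a<b}(Y_{ab}-R_{ab})\wedge\beta_{ab}+\sum_{a,b}Y_{ab}\wedge e_b\wedge\beta_a'.
\]
The map $\Pi$ kills the second sum, by the Bianchi identity $\sum_bR_{ab}\wedge e_b=0$. It sends a term of the first sum to
\[
\sum_{l\leq L-1}R_{ab}\wedge\Pi_l\beta_{ab}-\sum_{l\leq L}R_{ab}\wedge\Pi_l\beta_{ab}=-\Pi_L(R_{ab}\wedge\beta_{ab}).
\]
It remains to note that $\beta_{ab}$ and $\iota_{ab}\beta$ agree on $\mathcal T\oplus\mathcal S$.
\end{proof}

\subsubsection{Conclusion}

\begin{Pro}\label{lower}
$\|\omega_X\|_\infty\geq\ee^{-Cm\epsilon_m}/m!$.
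\end{Pro}
\begin{proof}
Apply $\Pi$ to Lemma \ref{reflection}. Since $\Pi\vol=\vol$ has norm $1$,
\begin{equation}\label{identity}
1\leq|\Pi\Av\Omega(\nu)|+|\Pi\,d\Av T|.
\end{equation}

\emph{The main term.} Apply Lemma \ref{mixture} to $\nu$, with all $z_i$ equal to $z$. By Lemma \ref{fisher} and the bound $|\varphi'|\leq1$, on $\mathcal T\oplus\mathcal S$ we have
\begin{equation}\label{Qbound}
Q\leq\lambda^{-2}|v|^2+\mathcal D(v)+Cm^{-3/5}|\dot F|^2.
\end{equation}
A product of any number of the eigenvalues of $\lambda^{-2}\Id+\mathcal D$ is at most $\lambda^{-2m}\ee^{\tr\mathcal D}$. So a unit multivector $\Xi\in\Lambda^j\mathcal T\otimes\Lambda^{2l}\mathcal S$ satisfies
\begin{equation}\label{Xibound}
|\Xi|_Q\leq\lambda^{-m}\,\ee^{\tr\mathcal D/2}\,(Cm^{-3/5})^l.
\end{equation}
We have $\lambda^{-m}\leq\exp(Cm^{19/20})$ and $\sqrt{m\Lambda}\leq\sqrt{m/z}=m^{39/40}$. Average over $F$ using Lemma \ref{fisher}, and then over $t$ using Lemma \ref{weight}. This gives
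\[
\|\Av\Omega(\nu)\|_l\leq\|c\|_\infty\,m!\,\binom{N+1}m^{1/2}\exp(Cm^{39/40})\,(Cm^{-3/5})^l.
\]
For large $m$ we have
\begin{equation}\label{gain}
C\sqrt{m\log m}\cdot Cm^{-3/5}\leq m^{-1/20}.
\end{equation}
Lemma \ref{substitution} and summation over $l$ therefore yield
\begin{equation}\label{main}
|\Pi\Av\Omega(\nu)|\leq\|c\|_\infty\,m!\,\binom{N+1}m^{1/2}\exp(Cm^{39/40}).
\end{equation}

\emph{The error term.} Apply Lemma \ref{mixture} on $[0,1]\times\mathcal F\times P$ to
\[
\mu=\sum_i\tau\varphi_i\nu_i+(1-\tau)w\,\nu_*.
\]
This sum has $N+2$ terms and total mass $w$. Take $z_i=z$ as before, and $z_*=1/m$. Then $\Lambda\leq2m$ and $\binom{N+2}m\leq2^{2m+2}$.

The new form $Q$ is at most $2$ on $\partial_\tau$, and by Lemma \ref{fisher} it is at most $1$ on the vector dual to $\theta_{ab}$. On $\mathcal T\oplus\mathcal S$ it satisfies \eqref{Qbound} once we add $(dw)^2+I_*/m$ to $\mathcal D$. The added form has trace at most $\lambda^{-2}(N+1)+Cm\leq Cm$, so \eqref{Xibound} holds with an extra factor $\ee^{Cm}$. For any vector $V$ we have $|V\wedge\Xi|_Q\leq|V|_Q|\Xi|_Q$. Integrating over $\tau$ and averaging as before, we get
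\[
\|\iota_{ab}\Av T\|_L\leq\|c\|_\infty\,m!\,\ee^{Cm}\,(Cm^{-3/5})^L.
\]
By \eqref{wedge}, the exterior product with $R_{ab}$ multiplies this norm by at most $\sqrt m\,|R_{ab}|$, and $\sum_{a<b}|R_{ab}|\leq Cm^2$ by \eqref{curvnorm}. Lemmas \ref{substitution} and \ref{truncation}, together with \eqref{gain}, now give
\begin{equation}\label{error}
|\Pi\,d\Av T|\leq\|c\|_\infty\,m!\,\ee^{C_0m}\,m^{-L/20},
\end{equation}
with a constant $C_0\geq1$ that depends only on $p$.

\emph{The choice of $L$.} Take $L=\lceil20C_0m/\log m\rceil$, which lies in the permitted range when $m$ is large. Then the right side of \eqref{error} is at most $\|c\|_\infty\,m!$. Moreover
\[
\binom{N+1}m=\binom{N+1}{s+1}\leq\Big(\frac{\ee(N+1)}{s+1}\Big)^{s+1}\leq\ee^{Cm\epsilon_m}.
\]
Inserting \eqref{main} and \eqref{error} in \eqref{identity}, we conclude that $1\leq\|c\|_\infty\,m!\,\ee^{Cm\epsilon_m}$. The proposition follows on taking the infimum over $c$.
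\end{proof}

\end{document}
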